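\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}

\title{A High-Order Pseudo-Mask for Compactly Supported Orthonormal Wavelets on Stratified Lie Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A wavelet transform is a local operation when the wavelets have compact support. On the real line, the Daubechies wavelets are orthonormal, compactly supported, and as smooth as desired. On noncommutative stratified Lie groups, the high-order orthonormal wavelets of Lemari\'e only decay exponentially. This article shows that the Daubechies theorem holds on every stratified group with a lattice and a conformal dilation of index $q$. For each finite $N$ there is an orthonormal basis of $L^2$ generated by $q-1$ compactly supported wavelets of class $C^N$, which have $N$ vanishing moments and come from a single scaling function. The case $N=\infty$ is impossible. The proof replaces the nonlocal mask obtained from a spline mass matrix by a pseudo-mask, which is a finite product of local factors and is exact on polynomials. On the Heisenberg group with its dyadic dilation, this gives fifteen wavelets of any prescribed smoothness.
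\end{abstract}

\noindent\textbf{AMS subject classifications.} 42C40, 43A80, 22E25, 41A15, 65T60

\section{Introduction}

The wavelets of Daubechies \cite{Dau} are a standard tool for the analysis of functions and the discretization of operators. They combine three properties. Orthonormality makes the mass matrix the identity, compact support makes the transform local, and smoothness with vanishing moments makes the approximation high-order. Their construction relies on the Fourier transform, which turns the orthogonality conditions into an identity for one trigonometric polynomial, and on the Fej\'er--Riesz factorization of that polynomial.

Neither tool is available in this form on a noncommutative stratified Lie group, although these groups, the Heisenberg group among them, are the model spaces of subelliptic analysis. In \cite{Lem}, Lemari\'e used splines to construct orthonormal wavelets on such groups. They have arbitrarily high finite smoothness and decay exponentially. Self-similar tiles give compactly supported but discontinuous bases \cite{Str}, and Lawton \cite{Law1} characterized the orthogonality of refinable functions on Lie groups. Compactly supported wavelets on the Heisenberg group are the subject of a report by Jawerth and Peng \cite{JP}, which we know only by citation. The later review in \cite{GM} credits high smoothness with fast decay to Lemari\'e alone, and the smooth systems built in \cite{GM,FM} are frames rather than bases. The wavelets of \cite{AH,HT} on general metric spaces are only H\"older continuous and have exponential tails, and both papers pose bounded support as an open problem. To our knowledge it has remained open since \cite{Lem} whether orthonormality, compact support and arbitrary smoothness can be combined on any noncommutative stratified group.

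The tails of spline wavelets come from the inverse square root of a mass matrix. Appleton and Helenbrook \cite{App} met the corresponding difficulty for triangular finite elements. They replaced the mass matrix by a substitute that is required to be exact only on polynomials up to a given degree, and they ordered the unknowns with the vertices first, so that the substitute is lower-triangular and needs only local operations. Our construction resembles theirs in both respects. Here the substitute replaces the two-scale mask, and the vertex-first triangular structure is what allows it to be built from local factors. A second ingredient is the approximation of unitary loops by polynomial loops through the Trotter formula \cite[\S3.5]{PS}. Lawton \cite{Law2} used such approximations, with prescribed zeros, for filters on the real line. We carry them out in a noncommutative convolution algebra.

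The paper first sets up filters on a lattice and a self-contained version of Lemari\'e's splines. The mass matrix is then diagonalized by a nonlocal change of basis, and the accuracy of a pseudo-mask is defined. It is shown that no compactly supported orthonormal wavelet is infinitely smooth. For finite smoothness, we construct an exact pseudo-mask and prove that it keeps the regularity of the splines. The main result is Theorem~\ref{thm:main}.

\section{A High-Order Interpolatory Multiresolution}

This section fixes the notation and constructs the splines from which the wavelets are derived. All functions are real-valued.

Let $G$ be a stratified Lie group of step $s$, with Lie algebra $\mathfrak g_1\oplus\dots\oplus\mathfrak g_s$, identity $o$, dilations $\delta_t$, and homogeneous dimension $Q$. We use exponential coordinates and Lebesgue measure. Fix an orthonormal basis $X_1,\dots,X_n$ of $\mathfrak g_1$, viewed as left-invariant vector fields. The Carnot--Carath\'eodory distance is $d$, its balls are $B(x,t)$, and $|x|=d(o,x)$. A \emph{word} of length $k$ is a product $X_{i_1}\cdots X_{i_k}$, and $\nabla^kf$ is the array of all such derivatives of $f$.

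Let $\Gamma\subset G$ be a lattice, that is, a discrete cocompact subgroup. A \emph{conformal dilation} is an automorphism $A$ with $A\Gamma\subset\Gamma$ whose differential acts on $\mathfrak g_1$ as $\lambda$ times an orthogonal map, for some $\lambda>1$. The basic example is $A=\delta_2$. We have
\begin{equation}\label{eq:scale}
|Ax|=\lambda|x|,\qquad |\nabla^k(f\circ A)|=\lambda^k|\nabla^kf|\circ A .
\end{equation}
The Jacobian of $A$ equals the \emph{index} $q=[\Gamma:A\Gamma]=\lambda^Q\ge2$. A ball of radius $t$ contains at most $C(1+t)^Q$ lattice points.

Let $\cP_k$ be the space of polynomials of homogeneous degree at most $k$. It is annihilated by $\nabla^{k+1}$ and is invariant under $A$ and under left and right translations \cite[Ch.~1]{FS}. We use four standard facts.
\begin{itemize}
\item[(F1)] A coordinate derivative of order $k$ is a combination, with polynomial coefficients, of words of length at most $sk$ \cite[Ch.~1]{FS}.
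\item[(F2)] If $f\in C^{k+1}$ and $x\in G$, there is $P\in\cP_k$ with $|f(y)-P(y)|\le C\,d(x,y)^{k+1}\sup|\nabla^{k+1}f|$ for all $y$ \cite[Cor.~1.44]{FS}.
\item[(F3)] On each ball $B$, $\|f-f_B\|_{L^2(B)}\le C_B\|\nabla f\|_{L^2(B)}$, where $f_B$ is the mean of $f$ \cite{Jer}.
\item[(F4)] A polynomial that vanishes on $\Gamma$ is zero \cite[Thm.~2.1]{Rag}.
\end{itemize}
By (F4), polynomials may be identified with their restrictions to $\Gamma$. The desired smoothness $N\ge1$ is fixed from now on, together with
\[
m=sN,\qquad r=s(m+1+\dim G).
\]
Constants may depend on $G$, $\Gamma$, $A$ and $N$.

\subsection{Filters and Masks}

For a sequence $c$ on $\Gamma$, let $R_\gamma c(\alpha)=c(\alpha\gamma)$, and let $\one_\gamma$ be the unit sequence at $\gamma$. A \emph{filter} is an operator
\[
T=\sum_{\gamma\in\Gamma}t(\gamma)R_\gamma,\qquad \|T\|=\sum_{\gamma}|t(\gamma)|(1+|\gamma|)^{m+1}<\infty .
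\]
Filters commute with left translations. They form a Banach algebra $\cA$, on which the $\ell^2$ adjoint is an isometric involution. A filter is \emph{rapid} if $t$ decays faster than every power of $|\gamma|$, and \emph{finite} if $t$ has finite support. Each filter maps $\cP_m$ to itself, which defines a continuous homomorphism
\[
\pi:\cA\to\operatorname{End}(\cP_m).
\]
We apply $\pi$ to matrices over $\cA$ entry by entry. The norm of such a matrix is the sum of the norms of its entries.

Choose $\epsilon_0=o,\epsilon_1,\dots,\epsilon_{q-1}$ so that $\Gamma$ is the disjoint union of the cosets $(A\Gamma)\epsilon_i$. A sequence $b$ is then identified with the column $(b_0,\dots,b_{q-1})^T$, where $b_i(\alpha)=b((A\alpha)\epsilon_i)$. The coarse points $A\Gamma$, which play the role of vertices, come first. In this form a filter acting on $b$ becomes a matrix in $\cA^{q\times q}$. This conversion is bounded, and it takes rapid filters to matrices with rapid entries.

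A \emph{mask} is a column $S\in\cA^q$. It maps sequences to sequences by
\[
(Sc)((A\alpha)\epsilon_i)=(S_ic)(\alpha),
\]
and it turns left translation by $\gamma$ into left translation by $A\gamma$. The constant unit columns are $\be_0,\dots,\be_{q-1}$.

The following lemma, of a type that goes back to Jaffard \cite{Jaf}, lets us take square roots.

\begin{lemma}\label{lem:root}
If $T$ is a rapid filter that is self-adjoint, positive and invertible on $\ell^2(\Gamma)$, then $T^{\pm1/2}$ are rapid. If a family of such filters is $C^1$ in $\cA$, so are its powers $\pm1/2$.
\end{lemma}
\begin{proof}
Let $K=(T-z)^{-1}$ for a complex $z$ outside the $\ell^2$ spectrum, and let $\rho$ be multiplication by $\min(|\alpha|,L)$. The $k$-fold commutator $\operatorname{ad}_\rho^kT$ has $\ell^2$ norm at most $\sum|t(\gamma)||\gamma|^k$, whatever $L$ is. Repeated use of $\operatorname{ad}_\rho K=-K(\operatorname{ad}_\rho T)K$ bounds $\operatorname{ad}_\rho^kK$ independently of $L$ as well. Since $\rho\one_o=0$, we have $(\operatorname{ad}_\rho^kK)\one_o=\rho^kK\one_o$. Letting $L\to\infty$ shows that $K\one_o$ decays faster than every power. As $K$ commutes with left translations, it is a rapid filter.

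Hence $T$ has its $\ell^2$ spectrum in the complexification of $\cA$, and in the analogous algebra for every polynomial weight. Both claims follow from the holomorphic functional calculus.
\end{proof}

\subsection{Cardinal Splines}

Write $\|f\|_{r,E}^2=\sum_{k\le r}\int_E|\nabla^kf|^2$, and let $\cH$ be the Hilbert space with norm $\|\cdot\|_{r,G}$. By (F1), the Euclidean Sobolev embedding and left invariance, functions locally in $\cH$ are of class $C^{m+1}$, and
\begin{equation}\label{eq:sob}
|\nabla^kf(x)|\le C\|f\|_{r,B(x,1)}\qquad(0\le k\le m+1).
\end{equation}
Choose $R$ so that the balls $B(\gamma,R-1)$, $\gamma\in\Gamma$, cover $G$, and so that no nonzero element of $\cP_{r-1}$ vanishes on $\Gamma\cap B(o,R-1)$. This is possible by (F4).

\begin{lemma}\label{lem:poin}
Let $B=B(\gamma,R)$ with $\gamma\in\Gamma$. If $f$ is locally in $\cH$ and vanishes on $\Gamma\cap B$, then $\|f\|_{r,B}\le C\|\nabla^rf\|_{L^2(B)}$.
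\end{lemma}
\begin{proof}
We may take $\gamma=o$. Let $\mathcal D$ be the span of the words of length less than $r$. By the Poincar\'e--Birkhoff--Witt theorem, $\dim\mathcal D=\dim\cP_{r-1}$. The pairing $(D,P)\mapsto\int_BDP$ is nondegenerate, because a polynomial of degree exactly $k$ is sent to a nonzero constant by some word of length $k$.

There is therefore $P\in\cP_{r-1}$ such that $D(f-P)$ has mean zero on $B$ for all $D\in\mathcal D$. Applying (F3) $r$ times gives $\|f-P\|_{r,B}\le C\|\nabla^rf\|_{L^2(B)}$. By \eqref{eq:sob}, the same quantity bounds $P=P-f$ on $\Gamma\cap B(o,R-1)$, and hence bounds $\|P\|_{r,B}$.
\end{proof}

Let $\cE(f,g)=\int_G\nabla^rf\cdot\nabla^rg$ and $\cH_0=\{f\in\cH: f|_\Gamma=0\}$. Summing Lemma~\ref{lem:poin} over $\gamma$ shows that $\cE$ is coercive on $\cH_0$. So there is a unique $\theta\in\cH$ with
\[
\theta|_\Gamma=\one_o,\qquad \cE(\theta,g)=0\quad\text{for all }g\in\cH_0 .
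\]
For polynomially bounded $c$, define the interpolant and its samples on the finer lattice by
\[
\cI c(x)=\sum_\gamma c(\gamma)\,\theta(\gamma^{-1}x),\qquad Zc=\big((\cI c)\circ A^{-1}\big)\big|_\Gamma .
\]
The next lemma shows that these sums converge. Its content is essentially in \cite{Lem}.

\begin{lemma}\label{lem:spline}
There is $a>0$ with $\|\theta\|_{r,B(x,1)}\le Ce^{-a|x|}$. Moreover, $\cI P=P$ for $P\in\cP_m$, and $\cI Zc=(\cI c)\circ A^{-1}$.
\end{lemma}
\begin{proof}
Take $\chi\in C_c^\infty(B(o,R))$ whose left translates by $\Gamma$ sum to one, and put $\eta_t(x)=\sum_{|\gamma|\le t}\chi(\gamma^{-1}x)$. Then $\eta_t=1$ for $|x|<t-R$ and $\eta_t=0$ for $|x|>t+R$. Each $\nabla^k\eta_t$ is bounded uniformly in $t$. If $h$ vanishes on $\Gamma\setminus\{o\}$ and $t>3R$, Lemma~\ref{lem:poin} gives
\begin{equation}\label{eq:ring}
\|h\|^2_{r,\{t-R\le|x|\le t+R\}}\le C\int_{t-3R<|x|<t+3R}|\nabla^rh|^2 .
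\end{equation}

Let $u(t)=\int_{|x|>t}|\nabla^r\theta|^2$. Test the equation for $\theta$ with $(1-\eta_t)\theta\in\cH_0$. The Leibniz rule and \eqref{eq:ring} give
\[
u(t+3R)\le C\big(u(t-3R)-u(t+3R)\big).
\]
Thus $u$ decays exponentially, and Lemma~\ref{lem:poin} gives the first claim.

The function $h=\cI P-P$ vanishes on $\Gamma$ and is $\cE$-orthogonal to the compactly supported elements of $\cH_0$. Let $v(t)=\int_{|x|<t}|\nabla^rh|^2$. Testing with $\eta_th$ gives
\[
v(t-3R)\le C\big(v(t+3R)-v(t-3R)\big).
\]
So $v$ is zero or grows exponentially. It grows at most polynomially, hence $v=0$, and $h=0$ by Lemma~\ref{lem:poin}.

Finally, $g\in\cH_0$ implies $g\circ A\in\cH_0$. By the bilinear form of \eqref{eq:scale}, $\cE(\theta\circ A^{-1},g)$ is a multiple of $\cE(\theta,g\circ A)=0$. The difference $\theta\circ A^{-1}-\cI Z\one_o$ therefore lies in $\cH_0$ and is $\cE$-orthogonal to $\cH_0$, so it vanishes. Translating and summing gives the last claim.
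\end{proof}

The operator $Z$ is a mask with rapid entries $Z_i=\sum_\gamma\theta(\gamma^{-1}A^{-1}\epsilon_i)R_\gamma$. Interpolation leaves the values at the coarse points unchanged, so
\begin{equation}\label{eq:Z0}
Z_0=1 .
\end{equation}

\section{Diagonal Mass Matrix}

The mass matrix of the splines is the rapid filter
\[
M=\sum_\gamma\Big(\int_G\theta(x)\theta(\gamma^{-1}x)\,dx\Big)R_\gamma,\qquad \langle Mc,c\rangle=\|\cI c\|_{L^2}^2 .
\]
It is invertible on $\ell^2$. To see this, let $g(\gamma)=\sup_{B(\gamma,1)}|\nabla\cI c|$. The decay of $\nabla\theta$ and Young's inequality give $\|g\|_{\ell^2}\le C\|c\|_{\ell^2}$. For small $\varepsilon$ the balls $B(\gamma,\varepsilon)$ are disjoint, and on them $|c(\gamma)|\le|\cI c|+\varepsilon g(\gamma)$. Hence $\|c\|_{\ell^2}\le C_\varepsilon\|\cI c\|_{L^2}+C\varepsilon\|c\|_{\ell^2}$, and the last term can be absorbed.

\subsection{A Nonlocal Change of Basis}

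The mass matrix becomes the identity after the change of basis $M^{-1/2}$. Define
\[
J=\cI M^{-1/2},\qquad S=M^{1/2}ZM^{-1/2}.
\]
By Lemma~\ref{lem:root}, $S$ is a rapid mask, and $\nabla^kJ\one_o$ decays faster than every power for $k\le m+1$. The map $J:\ell^2(\Gamma)\to L^2(G)$ is an isometry, and Lemma~\ref{lem:spline} gives
\begin{equation}\label{eq:JS}
(JSc)\circ A=Jc,\qquad S^*S=q,\qquad J\cP_m=\cP_m,\qquad S\cP_m\subset\cP_m .
\end{equation}
Thus $J\one_o$ is an orthonormal scaling function with mask $S$. Its support is not controlled, because $S$ need not be finite.

We therefore look for a substitute. A \emph{pseudo-mask} is a column
\[
\widetilde S=\sqrt q\,U\be_0,
\]
where $U\in\cA^{q\times q}$ has finite entries and $U^*U=UU^*=1$. In analogy with the definition in \cite{App}, it is \emph{$m$-exact} if
\begin{equation}\label{eq:exact}
\widetilde SP=SP\quad\text{for all }P\in\cP_m,\qquad\text{that is,}\quad\pi(\widetilde S)=\pi(S).
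\end{equation}

\subsection{No Infinitely Smooth Wavelet Exists}

The smoothness sought in this paper is finite, and this cannot be improved. The argument adapts the usual one on the line.

\begin{theorem}\label{thm:no}
If $\psi\in C_c^\infty(G)$ is orthogonal to $\psi(\gamma^{-1}A^j\,\cdot)$ for all $\gamma\in\Gamma$ and $j\ge1$, then $\psi=0$.
\end{theorem}
\begin{proof}
Assume that $\psi\ne0$. By the Weierstrass theorem there is a least $k$ such that $\psi$ is not orthogonal to $\cP_k$. For smooth $f$, let $f_k(x,\cdot)$ be the part of homogeneous degree $k$ in the Taylor series of $y\mapsto f(xy)$ at $o$. Then
\[
Df(x)=\int f_k(x,y)\psi(y)\,dy
\]
defines a nonzero, homogeneous, left-invariant differential operator.

Write $A=\delta_\lambda O$. The automorphism $O$ lies in a compact group, so $O^{-j}$ tends to the identity along some sequence $j\to\infty$. Given $x$, choose $x_j\in A^{-j}\Gamma$ with $x_j\to x$. The hypothesis gives
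\[
\lambda^{jk}\int\psi(x_j\,A^{-j}y)\,\psi(y)\,dy=0 .
\]
Expand the first factor about $x_j$. The terms of degree less than $k$ integrate to zero, and the remainder contributes $O(\lambda^{-j})$. In the limit, $D\psi(x)=0$. By homogeneity, $D(\psi\circ\delta_t)=0$ for all $t>0$.

The operator $D$ has polynomial coefficients, and its principal symbol at $o$ is nonzero. Choose a linear function $\ell$ whose level sets are noncharacteristic in a neighborhood of $o$. For large $t$ this neighborhood contains the support of $\psi\circ\delta_t$. Holmgren's theorem \cite[Thm.~8.6.5]{Hor} states that a solution vanishing on one side of such a level set vanishes near it. This is a contradiction at a point where $\ell$ is largest on the support.
\end{proof}

\section{A Lower-Triangular Method}

In this section we construct $m$-exact pseudo-masks arbitrarily close to $S$ and show that they generate the desired wavelets.

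By \eqref{eq:Z0}, the mask $Z$ is the first column of a unit lower-triangular matrix. Its off-diagonal part can be switched on gradually without loss of invertibility, and so can the mass matrix. For $0\le\tau\le1$, let
\[
L_\tau=\begin{bmatrix}1&&&\\ \tau Z_1&1&&\\ \vdots&&\ddots&\\ \tau Z_{q-1}&&&1\end{bmatrix},\qquad M_\tau=(1-\tau)+\tau M,\qquad B_\tau=M_\tau^{1/2}L_\tau\be_0 .
\]
Since $\|L_\tau\be_0c\|_{\ell^2}\ge\|c\|_{\ell^2}$, the rapid filter $B_\tau^*B_\tau$ is positive and invertible. By Lemma~\ref{lem:root}, the masks $W_\tau=B_\tau(B_\tau^*B_\tau)^{-1/2}$ form a $C^1$ path in $\cA^q$. Lemma~\ref{lem:spline} gives $Z^*MZ=qM$, so
\begin{equation}\label{eq:path}
W_\tau^*W_\tau=1,\qquad W_0=\be_0,\qquad W_1=q^{-1/2}S .
\end{equation}

\subsection{Defining $U$}

The local factors are plane rotations. For $i\ne j$ and $\gamma\in\Gamma$, let $\Omega=E_{ij}R_\gamma-E_{ji}R_\gamma^*$, where the $E_{ij}$ are matrix units. Then $\exp(t\Omega)$ differs from the identity only in the block
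\begin{equation}\label{eq:rot}
\begin{bmatrix}\cos t&\sin t\,R_\gamma\\-\sin t\,R_\gamma^*&\cos t\end{bmatrix}.
\end{equation}
Let $\cU$ be the group generated by these rotations. Its elements are orthogonal and have finite entries.

Let $\mathcal O$ be the set of all conjugates of the matrices $\Omega$ by elements of $\cU$, so that $\exp(t\Omega)\in\cU$ for every $\Omega\in\mathcal O$. Let $\mathfrak k$ be the closed linear span of $\mathcal O$ in $\cA^{q\times q}$. Then $\mathfrak k$ contains
\begin{equation}\label{eq:k}
E_{j0}y-E_{0j}y^*\quad(y\in\cA,\ j\ge1),\qquad (E_{00}-E_{11})v\quad(v\in\cA,\ v^*=-v).
\end{equation}
The first family is a limit of linear combinations of the matrices $\Omega$. For $j=1$ and $y=v$ it equals $(E_{10}+E_{01})v$. Conjugating this by a constant rotation through $45^\circ$ gives the second family.

\begin{lemma}\label{lem:lift}
There is a $C^1$ path of orthogonal matrices $U_\tau\in\cA^{q\times q}$ with $U_0=1$, $U_\tau\be_0=W_\tau$ and $U_\tau^*\dot U_\tau\in\mathfrak k$.
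\end{lemma}
\begin{proof}
We omit the subscript $\tau$. By \eqref{eq:path}, $v=W^*\dot W$ is skew. The matrix
\[
Y=\dot WW^*-W\dot W^*-WvW^*
\]
is skew and satisfies $YW=\dot W$. Solve the linear equations $\dot V=YV$ in $\cA^{q\times q}$ and $\dot\kappa=-\kappa v$ in $\cA$, with initial value $1$ in both cases. The solutions are orthogonal, and $V\be_0=W$ by uniqueness.

Let $y=V^*\dot W$, so that $y_0=v$. Since $V^*W=\be_0$,
\[
V^*\dot V=y\be_0^*-\be_0y^*-E_{00}v=E_{00}v+\sum_{j\ge1}(E_{j0}y_j-E_{0j}y_j^*).
\]
Put $U=V\operatorname{diag}(1,\kappa,1,\dots,1)$. Then $U\be_0=W$. The matrix $U^*\dot U$ is obtained from $V^*\dot V$ by replacing $y_1$ with $\kappa^*y_1$ and adding $-E_{11}v$. It belongs to $\mathfrak k$ by \eqref{eq:k}.
\end{proof}

The Trotter formula now approximates $U_1$ by elements of $\cU$. Exactness is a condition in a finite-dimensional Lie group, and it can be restored by finitely many further rotations.

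\begin{theorem}\label{thm:mask}
For every $\varepsilon>0$ there is $U\in\cU$ such that $\widetilde S=\sqrt q\,U\be_0$ is $m$-exact and $\|\widetilde S-S\|<\varepsilon$.
\end{theorem}
\begin{proof}
The space $\mathfrak h=\pi(\mathfrak k)$ is finite-dimensional and is spanned by $\pi(\mathcal O)$. It is a Lie algebra, as is seen by differentiating $\pi(\exp(t\Omega)\,\Omega'\exp(-t\Omega))\in\mathfrak h$ at $t=0$, for $\Omega,\Omega'\in\mathcal O$. Let $H\subset GL(\cP_m^q)$ be the corresponding connected Lie subgroup, with its Lie group topology. It contains $\pi(\cU)$. Let $\mathcal G$ be the closure of
\[
\{(U,\pi(U)):U\in\cU\}\quad\text{in}\quad GL_q(\cA)\times H .
\]
This is a closed subgroup.

The Trotter product formula holds in both factors. Hence $(\exp X,\exp\pi(X))\in\mathcal G$ for $X$ in the span of $\mathcal O$, and by continuity for all $X\in\mathfrak k$. Take $X_\tau=U_\tau^*\dot U_\tau$ from Lemma~\ref{lem:lift}. The products
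\[
\exp(X_0/n)\exp(X_{1/n}/n)\cdots\exp(X_{(n-1)/n}/n)
\]
converge to $U_1$. Their images converge in $H$ to the time-one solution of $\dot h=h\,\pi(X_\tau)$ with $h(0)=1$, which is $\pi(U_1)$. Thus $(U_1,\pi(U_1))\in\mathcal G$. In other words, there are $U^{(n)}\in\cU$ with
\[
U^{(n)}\to U_1\ \text{ in }\cA^{q\times q},\qquad \pi(U^{(n)})^{-1}\pi(U_1)\to1\ \text{ in }H .
\]

Choose $\Omega_1,\dots,\Omega_l\in\mathcal O$ whose images form a basis of $\mathfrak h$, and let
\[
F(t)=\exp(t_1\Omega_1)\cdots\exp(t_l\Omega_l)\in\cU .
\]
The map $t\mapsto\pi(F(t))$ is a chart of $H$ at the identity. For large $n$ there are therefore $t^{(n)}\to0$ with $\pi(U^{(n)}F(t^{(n)}))=\pi(U_1)$. The matrices $U^{(n)}F(t^{(n)})$ lie in $\cU$ and converge to $U_1$, whose first column is $q^{-1/2}S$. Any sufficiently late one will do.
\end{proof}

\subsection{Regularity of the Pseudo-Mask}

The distance of a sequence from being locally polynomial is measured by the seminorm
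\[
\omega(c)=\sup_{\alpha\in\Gamma}\ \inf_{P\in\cP_m}\ \sup_{\beta\in\Gamma}\frac{|c(\beta)-P(\beta)|}{(1+d(\alpha,\beta))^{m+1}} .
\]
Let $T$ be a filter or a mask, and let $\omega(c)<\infty$. Then
\begin{align}
\omega(Tc)&\le C\|T\|\,\omega(c)&&\text{if }T\cP_m\subset\cP_m,\label{eq:om1}\\
\|Tc\|_\infty&\le C\|T\|\,\omega(c)&&\text{if }T\cP_m=0.\label{eq:om2}
\end{align}
To verify these bounds, fix $\alpha$ and $w>\omega(c)$, and take $P$ with $|c(\beta)-P(\beta)|\le w(1+d(\alpha,\beta))^{m+1}$ for all $\beta$. Since $d(\alpha,\beta\gamma)\le d(\alpha,\beta)+|\gamma|$, each entry $T_j$ of $T$ satisfies
\[
|T_j(c-P)(\beta)|\le\|T_j\|\,w\,(1+d(\alpha,\beta))^{m+1}.
\]
Taking $\beta=\alpha$ gives \eqref{eq:om2}. Comparing $Tc$ with the polynomial $TP$ gives \eqref{eq:om1}. For a mask, this last step uses $1+d(\alpha,\beta)\le C\big(1+d((A\alpha)\epsilon_i,(A\beta)\epsilon_j)\big)$.

\begin{lemma}\label{lem:contract}
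If $\widetilde S$ is $m$-exact and $\|\widetilde S-S\|$ is small enough, then
\[
\omega(\widetilde S^nc)\le C\lambda^{-n(m+1/2)}\omega(c)\qquad(n\ge0).
\]
\end{lemma}
\begin{proof}
We have $\nabla^{m+1}\cI c=\nabla^{m+1}\cI(c-P)$ for every $P\in\cP_m$. At a point $x$, choose $P$ adapted to a lattice point within distance $R$ of $x$. The decay of $\nabla^{m+1}\theta$ then gives $\sup|\nabla^{m+1}\cI c|\le C\omega(c)$.

By Lemma~\ref{lem:spline}, $Z^nc$ is the restriction of $(\cI c)\circ A^{-n}$ to $\Gamma$. So (F2) and \eqref{eq:scale} give $\omega(Z^nc)\le C\lambda^{-n(m+1)}\omega(c)$. By \eqref{eq:om1}, the same bound holds for $S^n=M^{1/2}Z^nM^{-1/2}$. Fix $n_0$ such that
\[
\omega(S^{n_0}c)\le\tfrac12\lambda^{-n_0(m+1/2)}\omega(c).
\]

In the identity $\widetilde S^{n_0}-S^{n_0}=\sum_{k<n_0}\widetilde S^k(\widetilde S-S)S^{n_0-1-k}$, every factor maps $\cP_m$ into itself. By \eqref{eq:om1}, the norm of this difference with respect to $\omega$ is $O(\|\widetilde S-S\|)$. Hence $\omega(\widetilde S^{n_0}c)\le\lambda^{-n_0(m+1/2)}\omega(c)$ once $\|\widetilde S-S\|$ is small. Iterating proves the lemma.
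\end{proof}

\subsection{The Wavelet Basis}

Fix $U$ and $\widetilde S$ as in Theorem~\ref{thm:mask}, with $\varepsilon$ small enough for Lemma~\ref{lem:contract}. We refine $n$ times with the pseudo-mask and then reconstruct with the splines:
\[
J_nc=(J\widetilde S^nc)\circ A^n,\qquad \phi_n=J_n\one_o .
\]
Each $J_n$ commutes with left translations by $\Gamma$. It is an isometry from $\ell^2$ to $L^2$, because $\widetilde S^*\widetilde S=q$. By \eqref{eq:JS},
\begin{equation}\label{eq:tele}
J_{n+1}c-J_nc=\big(J(\widetilde S-S)\widetilde S^nc\big)\circ A^{n+1}.
\end{equation}

\begin{lemma}\label{lem:phi}
The functions $\phi_n$ converge to a compactly supported $\phi\in C^N(G)$. The map $\widetilde Jc(x)=\sum_\gamma c(\gamma)\phi(\gamma^{-1}x)$ is an isometry from $\ell^2$ to $L^2$, and
\[
\widetilde Jc=(\widetilde J\widetilde Sc)\circ A,\qquad \widetilde J\cP_m=\cP_m .
\]
\end{lemma}
\begin{proof}
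For $k\le m$ we have $\|\nabla^kJb\|_\infty\le C\|b\|_\infty$. Apply this in \eqref{eq:tele}, and use \eqref{eq:scale}, \eqref{eq:exact}, \eqref{eq:om2} and Lemma~\ref{lem:contract}. The result is
\[
\|\nabla^k(\phi_{n+1}-\phi_n)\|_\infty\le C\lambda^{nk}\lambda^{-n(m+1/2)}\qquad(0\le k\le m).
\]
These bounds are summable. Since $m=sN$, (F1) shows that $\phi_n$ converges in $C^N$ on compact sets. It also converges uniformly on $G$.

The mask $\widetilde S$ is finite, so $b_n=\widetilde S^n\one_o$ is supported in $B(o,\rho\lambda^n)$ for some fixed $\rho$. From $\|b_n\|_{\ell^2}=q^{n/2}$ we get $\|b_n\|_{\ell^1}\le Cq^n$. The decay of $J\one_o$ then gives, for every $K$,
\[
|\phi_n(x)|\le C_K\,q^n\big(\lambda^n(|x|-\rho)\big)^{-K}\qquad(|x|\ge\rho+1).
\]
Taking $K>Q$ shows that $\phi$ has compact support, and that $|\phi_n(x)|\le C_K(1+|x|)^{-K}$ uniformly in $n$.

By dominated convergence, $\phi_n\to\phi$ in $L^2$, so the translates of $\phi$ are orthonormal. Likewise $J_nc\to\widetilde Jc$ pointwise for polynomially bounded $c$. The refinement identity is the limit of $J_{n+1}c=(J_n\widetilde Sc)\circ A$. For $P\in\cP_m$, the right side of \eqref{eq:tele} vanishes by exactness. Hence $\widetilde JP=JP$, and $\widetilde J\cP_m=\cP_m$ by \eqref{eq:JS}.
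\end{proof}

The remaining columns of $U$ supply the wavelets, so no separate matrix completion is needed.

\begin{theorem}\label{thm:main}
Let $G$ be a stratified Lie group of step $s$, let $\Gamma$ be a lattice in $G$, and let $A$ be a conformal dilation of index $q$. For every $N\ge1$ there are real, compactly supported functions $\phi,\psi_1,\dots,\psi_{q-1}\in C^N(G)$ with the following properties.
\begin{itemize}
\item[(i)] The translates $\phi(\gamma^{-1}x)$, $\gamma\in\Gamma$, are orthonormal. The functions $\phi$ and $\psi_i$ are finite linear combinations of the functions $\phi(\gamma^{-1}Ax)$.
\item[(ii)] The functions
\[
q^{j/2}\,\psi_i(\gamma^{-1}A^jx),\qquad j\in\mathbb Z,\quad\gamma\in\Gamma,\quad1\le i\le q-1,
\]
form an orthonormal basis of $L^2(G)$.
\item[(iii)] Every $P\in\cP_{sN}$ is a locally finite combination of the translates of $\phi$, and $\int_GP\psi_i=0$ for $1\le i\le q-1$.
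\end{itemize}
\end{theorem}
\begin{proof}
Take $\phi$ from Lemma~\ref{lem:phi}, and define
\[
\psi_i=\sqrt q\,(\widetilde J\,U\be_i\one_o)\circ A\qquad(0\le i\le q-1).
\]
Then $\psi_0=\phi$. The entries of $U$ are finite, which proves (i) and shows that each $\psi_i$ is compactly supported and of class $C^N$.

Let $V_j=\{(\widetilde Jb)\circ A^j:b\in\ell^2\}$. The map $b\mapsto\sqrt q\,(\widetilde Jb)\circ A$ is an isometry of $\ell^2$ onto $V_1$, and it sends $U\be_i\one_\gamma$ to $\psi_i(\gamma^{-1}\cdot)$. Since $U$ is orthogonal, the translates of $\psi_0,\dots,\psi_{q-1}$ form an orthonormal basis of $V_1$. The translates of $\psi_1,\dots,\psi_{q-1}$ therefore form one of $V_1\ominus V_0$.

The first part of (iii) is in Lemma~\ref{lem:phi}. The second part follows because $\psi_i$ has compact support and is orthogonal to every translate of $\phi$.

For (ii), it remains to show that $\bigcup V_j$ is dense and that $\bigcap V_j=\{0\}$. The orthogonal projection $\Pi_j$ onto $V_j$ has the kernel
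\[
q^j\sum_\gamma\phi(\gamma^{-1}A^jx)\,\phi(\gamma^{-1}A^jy).
\]
This kernel is bounded by $Cq^j$ and vanishes for $d(x,y)>C\lambda^{-j}$. It has integral one in $y$, by (iii) with $P=1$ and orthonormality. Let $f$ be continuous with compact support. As $j\to\infty$, $\Pi_jf\to f$ uniformly with supports in a fixed compact set, and hence in $L^2$. As $j\to-\infty$,
\[
\|\Pi_jf\|_{L^2}^2=\langle\Pi_jf,f\rangle\le Cq^j\|f\|_{L^1}^2\to0 .
\]
Such functions $f$ are dense in $L^2$, which completes the proof.
\end{proof}

\subsection{A Brief Example}

The Heisenberg group is $\mathbb R^3$ with the product
\[
(x,y,t)(x',y',t')=(x+x',\,y+y',\,t+t'+xy'-yx').
\]
Take $\Gamma=\mathbb Z^3$, $X_1=\partial_x-y\partial_t$ and $X_2=\partial_y+x\partial_t$. The dyadic dilation $A(x,y,t)=(2x,2y,4t)$ has index $16$, so Theorem~\ref{thm:main} gives fifteen compactly supported wavelets of class $C^N$. The automorphism $A(x,y,t)=(x-y,x+y,2t)$ is conformal with $\lambda=\sqrt2$ and index $4$. For this dilation three wavelets suffice.

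More generally, suppose that the Lie algebra has a basis adapted to the strata with rational structure constants. By the Baker--Campbell--Hausdorff formula, a suitable integer multiple of the integer span of this basis is a lattice in $G$. It is mapped into itself by $\delta_2$, and the theorem gives $2^Q-1$ wavelets.

In every case the transform between two levels is a finite product of the rotations \eqref{eq:rot}. As in the lifting scheme \cite{DS}, for $|t|<\pi$ and $a=\tan(t/2)$ such a rotation equals
\[
\begin{bmatrix}1&aR_\gamma\\0&1\end{bmatrix}
\begin{bmatrix}1&0\\-\sin t\,R_\gamma^*&1\end{bmatrix}
\begin{bmatrix}1&aR_\gamma\\0&1\end{bmatrix}.
\]
The transform and its inverse thus consist of finitely many triangular sweeps, each of which updates an unknown from one neighbor.

\section{Conclusion}

On every stratified Lie group with a lattice and a conformal dilation, there are compactly supported orthonormal wavelets of any finite smoothness (Thm.~\ref{thm:main}), and there are none of infinite smoothness (Thm.~\ref{thm:no}). The construction resembles the pseudo-mass matrix strategy: a nonlocal operator that comes from a mass matrix is replaced by a product of local factors that agrees with it on polynomials. The proof gives no bound on the size of the supports in terms of $N$. It also does not cover nonconformal dilations or groups without a lattice, and these questions are left for further work.

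\end{document}
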